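\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\va}{\boldsymbol{a}}
\newcommand{\vc}{\boldsymbol{c}}
\newcommand{\vj}{\boldsymbol{j}}
\newcommand{\vu}{\boldsymbol{u}}
\newcommand{\vx}{\boldsymbol{x}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\Link}{\mathrm{Link}}
\newcommand{\Start}{\mathrm{Start}}
\newcommand{\score}{\mathrm{sc}}
\newcommand{\clip}{\mathrm{clip}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\QQ}{\mathrm{QQC}}
\DeclareMathOperator*{\E}{\mathbb{E}}

\title{Few versus Many Players:\\ Quantum Query Complexity of Approximate Nash Equilibria}
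\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the quantum query complexity of approximate Nash equilibria (ANE) in games with a fixed number of players. For every $n\ge2$ there is a constant $\eps>0$ such that a quantum algorithm needs $m^{n-o(1)}$ payoff queries to find an $\eps$-ANE of an $n$-player, $m$-action game, even with inverse-polynomial success probability. Quantum algorithms thus have no polynomial advantage over reading the whole game. For two players this extends the randomized query lower bound of G\"o\"os and Rubinstein \cite{GR18} to quantum algorithms, against which their reduction cannot give more than about $m$.

Large games behave differently. We give a quantum algorithm that finds an $\eps$-well-supported equilibrium of a binary-action, $n$-player game with $O(1.6^n)$ queries, for any $\eps\ge1/\poly(n)$. The lower bound rests on an End-of-Line instance that is stored, by secret sharing, in a table far smaller than its vertex set.
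\end{abstract}

\section{Introduction}\label{sec:intro}

Nash \cite{Nash50} proved that every finite game has an equilibrium in mixed strategies, but his proof gives no efficient way to find one. Two decades of work suggest that there is none. The problem is PPAD-complete \cite{DGP09,CDT09}, and in black-box models it can cost nearly as much as reading the entire game \cite{GR18}. The black-box bounds need no complexity assumption, and they apply to every classical procedure that learns about a game by trying out strategy profiles.

This paper asks whether they apply to quantum procedures too. An unknown game has $n$ players, $m$ actions per player and payoffs in $[0,1]$. An algorithm with unlimited computing power may query, in superposition, the payoffs at pure profiles $\va\in[m]^n$. It must output an \emph{$\eps$-approximate Nash equilibrium} (ANE), that is, a mixed profile at which no player can gain more than $\eps$ by deviating. Reading the game takes $m^n$ queries. Grover's algorithm \cite{Gro96} speeds up unstructured search quadratically, so one might expect about $m^{n/2}$ quantum queries to suffice. We show that this is false.

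\subsubsection*{Prior Results and Related Work}

For binary-action games, Hart and Nisan \cite{HN13} proved an exponential lower bound for deterministic algorithms. Babichenko \cite{Bab16} proved that randomized algorithms need $2^{\Omega(n)}$ queries to find a \emph{well-supported} approximate equilibrium (WSNE). Chen, Cheng and Tang \cite{CCT17} reduced WSNE to ANE and obtained the bound $2^{\Omega(n/\log n)}$ for ANE with constant $\eps$. Rubinstein \cite{Rub16} improved this to $2^{\Omega(n)}$, and Babichenko and Rubinstein \cite{BR17} extended it to communication protocols.

For two players, Fearnley and Savani \cite{FS16} showed that deterministic algorithms need $\Omega(m^2)$ queries. G\"o\"os and Rubinstein \cite{GR18} proved the bound $m^{2-o(1)}$ for randomized algorithms, and even for randomized communication. Recent progress on the hardness of approximation, such as the announced proof of the PCP conjecture for PPAD \cite{Ope26} and the amplification theorem of Deng, Li, Wang and Zhang \cite{DLWZ26}, concerns running time and rests on the hardness of PPAD.

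On the quantum side, quadratic speedups are known for several neighboring problems. With constant $\eps$ and $n$, about $\sqrt m$ queries suffice for zero-sum games \cite{vAG19} and for correlated equilibria \cite{LWZ25}. For Brouwer fixed points on high-dimensional grids, Chen, Sun and Teng \cite{CST10} showed that Grover search is essentially optimal. For Nash equilibria of general two-player games, we know of no earlier quantum lower bound that is superlinear in $m$.

\subsubsection*{Our Results}

Let $\QQ_p(\mathbf{ANE}(n,m,\eps))$ be the least number of queries with which a quantum algorithm finds an $\eps$-ANE of every $n$-player, $m$-action game with probability at least $p$. Define $\QQ_p(\mathbf{WSNE}(n,m,\eps))$ in the same way.

\begin{theorem}[Main]\label{thm:main}
For every $n\ge2$ there is a constant $\eps>0$ such that, for every constant $C>0$ and as $m\to\infty$,
\[
\QQ_p(\mathbf{ANE}(n,m,\eps))=m^{n-o(1)},\qquad\text{where } p=m^{-C}.
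\]
\end{theorem}

The bound also holds for larger success probabilities, for WSNE and for exact equilibria, since each of these only makes the task harder. It is optimal up to the $o(1)$ term. In particular, passing from zero-sum to general two-player games raises the quantum query complexity from about $\sqrt m$ to about $m^2$.

The theorem keeps the number of players fixed, and some such restriction is necessary. For the large games studied in \cite{Bab16,CCT17}, quantum algorithms beat exhaustive reading by an exponential factor.

\begin{theorem}\label{thm:large}
For every $\eps\ge1/\poly(n)$,
\[
\QQ_{2/3}(\mathbf{WSNE}(n,2,\eps))\le\big(9\sqrt2/8\big)^{n+o(n)}=O(1.6^n).
\]
\end{theorem}

So if $N=m^n$ is the size of the game, the quantum query complexity is $N^{1-o(1)}$ when there are few players and $O(N^{0.68})$ when each player has two actions.

\subsubsection*{Classical vs Quantum Hard Instances}

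The randomized lower bounds above embed a hidden path in the game, following Hirsch, Papadimitriou and Vavasis \cite{HPV89}. Every approximate equilibrium then reveals an end of the path. In these embeddings a vertex of the underlying graph is named by a single pure profile. There are thus at most $m^n$ vertices, and Grover search finds an end after inspecting about $m^{n/2}$ of them. No reduction of this kind can give a quantum lower bound much above $m^{n/2}$.

To go further we need a graph with many more vertices than the game has entries. A vertex must then be named by a \emph{mixed} profile, and different vertices must share payoff entries. This creates two difficulties. An entry must not betray the vertices that use it. And a constant $\eps$ must be enough to control a mixed profile whose support grows with the exponent we aim for.

\subsubsection*{Our Approach}

\emph{Hiding the line.} We start with a random table of about $M^n$ cells. A vertex is a list of $k$ addresses in $[M]$ for each player, and it selects a block of $k^n$ cells. For each vertex on the line, we overwrite its block with secret shares \cite{Sha79} of its own name and the names of its two neighbors. (Bloomier filters \cite{CKRT04} store a value under a key in a similar way.) Anyone who knows a vertex can take one step along the line. But any small part of a block is uniformly random, and we show that a quantum algorithm with $M^{n-\delta}$ queries cannot find a block to which it has not been led. This is related to the $k$-sum lower bound of Belovs and \v Spalek \cite{BS13}, and the proof uses Zhandry's idea of tracking queries in the Fourier basis \cite{Zha19}.

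We must also show that the algorithm cannot skip ahead along the line. We plant a second line that crosses the first at random, as in the encoding of parity by two paths \cite{BACS07}. By the polynomial method \cite{BBCMW01}, the algorithm cannot tell which of the two ends belongs to which line. Since it cannot find the second line at all, it finds neither end.

\emph{Building the game.} Each player's mixed strategy stores up to three consecutive vertices. As in \cite{GR18}, the address of a cell is split among the players, and an action carries only a small piece of any other data. Error correction makes each step tolerate a constant fraction of wrong pieces, so $\eps$ does not depend on $k$. A controller with ten real variables moves the stored vertices along the line. Its rule is a version of the vector field of \cite{HPV89}, and it can come to rest only at an end.

\emph{Large games.} With many players, a mixed profile has either low entropy, so that it lives in a small Hamming ball, or high entropy, so that a sparse random sample of the game determines its payoffs. We combine the two observations and run Grover search over the center of the ball.

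\subsubsection*{Organization}

Section~\ref{sec:prelim} gives the definitions. Section~\ref{sec:line} constructs the hidden line and proves that its ends are hard to find. Section~\ref{sec:reduc} reduces that problem to finding an ANE. Section~\ref{sec:proofs} proves the two theorems, and Section~\ref{sec:conclude} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

A game has payoff functions $u_i:[m]^n\to[0,1]$ for $i\in[n]$. They extend to mixed profiles $\vx=(\vx_1,\dots,\vx_n)$ by taking expectations, and $u_i(a,\vx_{-i})$ is the payoff of player $i$ when she switches to action $a$. Indices of players are read modulo $n$.

\begin{definition}
A profile $\vx$ is an \emph{$\eps$-ANE} if $u_i(\vx)\ge\max_a u_i(a,\vx_{-i})-\eps$ for every $i$. It is an \emph{$\eps$-WSNE} if $u_i(a',\vx_{-i})\ge\max_a u_i(a,\vx_{-i})-\eps$ for every $i$ and every $a'$ in the support of $\vx_i$.
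\end{definition}

\begin{definition}
A \emph{quantum query} to a table $X$ with entries in a finite abelian group is the unitary map $|e,y\rangle\mapsto|e,y+X(e)\rangle$. An algorithm alternates queries with unitaries that do not depend on $X$, and then measures its output. A game is the table that lists the $n$ payoffs, written in binary, at each pure profile.
\end{definition}

We use two standard facts.
\begin{enumerate}
\item Suppose that each entry of $X$ depends on at most $c$ bits of a string $\pi$. Then the probability of any given output of a $T$-query algorithm is a polynomial in $\pi$ of degree at most $2cT$ \cite{BBCMW01}.
\item If at least $t$ out of $N$ items satisfy a predicate, then $O(\sqrt{N/t})$ quantum evaluations of the predicate find such an item with probability $0.99$ \cite{BBHT98}.
\end{enumerate}
We write $\clip(y)=\min\{1,\max\{0,y\}\}$.

\section{A Hidden Line in a Small Table}\label{sec:line}

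Fix $n\ge2$. Let $k$ be a multiple of $100n$, and set
\[
h=10k^{n+1},\qquad M=q^{h^2/10},\qquad L=\left\lfloor \frac{M^n}{8(nk)^n}\right\rfloor,
\]
where $q\ge h^2$ is a prime. We think of $k$ as fixed and let $q$ grow.

An \emph{index} is an element $\vj\in[k]^n$, and we identify the indices with distinct points of $\F_q$. In the construction, a \emph{polynomial} is always a univariate polynomial over $\F_q$ of degree less than $k^n/10$. Two polynomials that agree on $k^n/10$ indices are equal.

A \emph{layer} is a pair $\omega=(\omega_1,\omega_2)\in[h]^2$. Let $\Enc:[M]\to\F_q^{[h]^2}$ be a Reed--Solomon code of dimension $h^2/10$. Distinct codewords agree in less than a tenth of the layers.

The table $X$ has a \emph{cell} $(\sigma,\vj,\vu)$ for each \emph{color} $\sigma\in\Z_3$, each index $\vj$ and each $\vu\in[M]^n$. A cell holds one symbol of $\F_q$ for each layer. A \emph{key} is an array $z=(z_{i,j})\in[M]^{n\times k}$. Its \emph{block} in color $\sigma$ consists of the $k^n$ cells
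\[
(\sigma,\vj,z(\vj)),\qquad\text{where } z(\vj)=(z_{1,j_1},\dots,z_{n,j_n}).
\]

\paragraph{The two lines.}
Choose \emph{planted} keys $z[t,c]$, for $0\le t\le L$ and $c\in\{0,1\}$, uniformly at random subject to the condition that any two agree in fewer than $n$ coordinates. The key $z[t,c]$ has color $t\bmod3$, and its block is taken in that color. The planted blocks are disjoint. A uniformly random key agrees with one of $2L+1$ given keys in $n$ coordinates with probability at most $(2L+1)(nk)^n/M^n\le1/2$. So such a choice exists, and:
\begin{itemize}
\item[(P)] Given all other planted keys, any event about one planted key is at most twice as likely as it is for a uniformly random key.
\end{itemize}
Choose uniform bits $\pi_1,\dots,\pi_L$, and let $z[t,c\oplus\pi_t]$ be the successor of $z[t-1,c]$. This forms two lines. The \emph{main line} begins at the \emph{start} $z^*=z[0,0]$, and the \emph{shadow line} begins at $z[0,1]$. The \emph{endpoints} are $z[0,1]$, $z[L,0]$ and $z[L,1]$. For a planted key $z$, let $z^{+1}$ be its successor, $z^{-1}$ its predecessor, and $z^0=z$. A missing successor or predecessor is replaced by $z$ itself.

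\paragraph{The table.}
Label the $3nk$ highest coefficients of a polynomial $g$ as $g\langle\Delta,i,j\rangle$, where $\Delta\in\{-1,0,+1\}$, $i\in[n]$ and $j\in[k]$. For each planted key $z$ and each layer $\omega$, let $f_{z,\omega}$ be the polynomial with
\[
f_{z,\omega}\langle\Delta,i,j\rangle=\Enc(z^\Delta_{i,j})_\omega,
\]
whose other coefficients are uniformly random. In layer $\omega$, the cell with index $\vj$ in the block of $z$ holds $f_{z,\omega}(\vj)$. Cells outside the planted blocks are uniformly random. The random coefficients and these cells are all chosen independently. Each $f_{z,\omega}$ has at least $k^n/20$ random lowest coefficients, so:
\begin{itemize}
\item[(I)] Given the two lines, any set of cells that meets each planted block in at most $k^n/20$ cells has independent, uniformly random contents.
\end{itemize}

We first show that only planted keys have blocks that look like shares. Call $X$ \emph{sound} if the following holds for every color $\sigma$ and key $y$. Whenever there are polynomials $g_\omega$ such that $g_\omega(\vj)=X(\sigma,\vj,y(\vj))_\omega$ for at least $90\%$ of the pairs $(\vj,\omega)$, the block of $y$ in color $\sigma$ shares more than $k^n/4$ cells with some planted block.

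\begin{lemma}\label{lem:sound}
The table is sound with probability at least $1-3M^{nk-k^n}$.
\end{lemma}

\begin{proof}
Fix the lines, and fix $\sigma$ and $y$ whose block shares at most $k^n/4$ cells with each planted block. For a planted key $z$ of color $\sigma$, let $a_i(z)$ count the $j$ with $y_{i,j}=z_{i,j}$. The two blocks share $v(z)=\prod_ia_i(z)$ cells. Call $z$ \emph{big} if $v(z)>k^n/20$. For a big key,
\[
\sum_ia_i(z)\ge n\,v(z)^{1/n}\ge nk/5.
\]
Planted keys pairwise agree in fewer than $n$ coordinates, so any $r$ of them satisfy $\sum_z\sum_ia_i(z)\le nk+n\binom r2$. Hence there are at most five big keys, and the sum of $v(z)^{1/n}$ over them is at most $k+10$. Together they cover at most
\[
(k^n/4)^{1-1/n}(k+10)\le0.6\,k^n
\]
cells of the block of $y$. By (I), the remaining cells are independent and uniform.

Polynomials that match $90\%$ of the block must match at least $0.3k^nh^2$ symbols in these remaining cells. There are $q^{0.1k^nh^2}$ choices for the polynomials and at most $2^{k^nh^2}$ choices for the matched positions. As $q\ge2^{10}$, such polynomials exist with probability at most $q^{-0.1k^nh^2}=M^{-k^n}$. A union bound over the $3M^{nk}$ pairs $(\sigma,y)$ finishes the proof.
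\end{proof}

\begin{lemma}\label{lem:hard}
For all $\delta,C>0$, the following holds if $k$ is large enough and $q$ is large enough in terms of $k$. A quantum algorithm that is given $z^*$ and makes $T\le M^{n-\delta}$ queries to $X$ outputs an endpoint with probability at most $M^{-C}$.
\end{lemma}

\begin{proof}
\emph{Step 1: the two last keys are equally likely outputs.}
Fix all the randomness except $\pi$. A cell in the block of $z[t,c]$ depends only on $\pi_t$ and $\pi_{t+1}$. So the probability $p_c(\pi)$ of the output $z[L,c]$ has degree at most $4T<L$, and it is uncorrelated with the parity of $\pi$. The main line ends at $z[L,\pi_1\oplus\dots\oplus\pi_L]$. The probabilities of finding the last key of the main line and of the shadow line therefore differ by
\[
\E_\pi\big[(-1)^{\pi_1+\dots+\pi_L}(p_0(\pi)-p_1(\pi))\big]=0.
\]
It now suffices to show that the output lies on the shadow line with probability at most $M^{-C}/2$.

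\smallskip
\emph{Step 2: the shadow line is hidden.}
Condition on the keys of the main line and on the contents of their blocks. Let $E$ be the set of all other cells, and let $G$ be the additive group of cell contents. Let $B$ denote the shadow line, which is still random.

The state of the algorithm after $\ell$ queries is a vector-valued function $\psi_\ell$ on $G^E$, and this function does not depend on $B$. We have $\psi_{\ell+1}=U_\ell O\psi_\ell$, where $O$ applies the query at each point of $G^E$ and $U_\ell$ is a fixed unitary. In the Fourier basis of the answer register, a query multiplies each basis state by a character of a single cell. Hence
\[
\psi_\ell=\sum_\chi\chi\cdot v_{\ell,\chi},
\]
where the $v_{\ell,\chi}$ are fixed vectors and $\chi$ ranges over the characters of $G^E$ that depend on at most $\ell$ cells.

For a vector-valued function $\psi$ on $G^E$, let $\|\psi\|_0$ be its $L^2$ norm under the uniform distribution. Let $\|\psi\|_B$ be its $L^2$ norm under the true distribution of the cells given $B$. Both $O$ and $U_\ell$ preserve both norms. The \emph{load} of a character is the largest number of cells in one block of $B$ on which it depends. The quotient of two characters of load at most $k^n/50+1$ has load at most $k^n/20$. By (I), such characters are orthonormal under both distributions. Thus
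\begin{equation}\label{eq:iso}
\|\psi\|_B=\|\psi\|_0\quad\text{if every character in $\psi$ has load at most $k^n/50+1$.}
\end{equation}

Let $\Pi$ delete all characters of load greater than $k^n/50$. It commutes with every operator that does not depend on the table. Put $d_\ell=\|\psi_\ell-\Pi\psi_\ell\|_0$. We have
\[
\psi_{\ell+1}-\Pi\psi_{\ell+1}=U_\ell\big[O(\psi_\ell-\Pi\psi_\ell)+(O\Pi\psi_\ell-\Pi O\psi_\ell)\big].
\]
A query raises the load by at most one, so (\ref{eq:iso}) applies to the last bracket. Its norm is at most
\[
\|O\Pi\psi_\ell-O\psi_\ell\|_0+\|O\psi_\ell-\Pi O\psi_\ell\|_0=d_\ell+d_{\ell+1}.
\]
By induction, $\|\psi_T-\Pi\psi_T\|_B\le2\sum_{\ell\le T}d_\ell$, where $d_0=0$. Let $Q$ project onto the outputs that are keys of $B$. Using (\ref{eq:iso}) once more,
\begin{equation}\label{eq:amp}
\|Q\psi_T\|_B\le\|Q\Pi\psi_T\|_0+2\sum_{\ell\le T}d_\ell\le\|Q\psi_T\|_0+2\sum_{\ell\le T}d_\ell.
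\end{equation}

We now average over $B$. The function $\psi_T$ does not depend on $B$, so (P) gives
\[
\E_B\|Q\psi_T\|_0^2\le2(L+1)M^{-nk}\le M^{n-nk}.
\]
Next fix a character that depends on at most $T$ cells, and let $r=k/(50n)$. If its load exceeds $k^n/50$, we can greedily pick $r$ of its cells that lie in one block of $B$ and whose indices pairwise differ in every coordinate. This is because each pick excludes at most $nk^{n-1}$ indices. Such a set of $r$ cells prescribes $nr$ coordinates of a key. By (P), the load therefore exceeds $k^n/50$ with probability at most
\[
(L+1)\cdot T^r\cdot2M^{-nr}\le M^{n-\delta r}.
\]
Since $\sum_\chi\|v_{\ell,\chi}\|^2=1$, it follows that $\E_Bd_\ell^2\le M^{n-\delta r}$. By (\ref{eq:amp}) and Minkowski's inequality, the output lies on the shadow line with probability at most
\[
\Big(M^{(n-nk)/2}+2M^n\cdot M^{(n-\delta r)/2}\Big)^2.
\]
This is below $M^{-C}/2$ when $k$ is large.
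\end{proof}

\section{A Reduction from Hidden Lines to Approximate Nash Equilibria}\label{sec:reduc}

We now turn the table into a game whose approximate equilibria reveal an endpoint. Throughout this section, constants may depend on $n$ but not on $k$ or $q$.

\subsection{Node games}

It is convenient to let each player control many agents, and to let payoffs depend on a few statistics of the whole profile.

In a \emph{node game}, player $i$ owns a finite set $V_i$ of \emph{nodes} with a distribution $\mu_i$, and each node has a finite set of actions. An \emph{outcome} $o$ lists, for each player, one of her nodes and one action of that node. There is a \emph{statistic} $\Phi(o)\in[0,1]^d$, and there are payoffs $U_i(o;\theta)\in[0,1]$ that are $\Lambda$-Lipschitz in $\theta\in[0,1]^d$.

A profile $x$ gives each node a mixed action. It generates a random outcome, in which the players independently draw a node from $\mu_i$ and then an action from $x$. Let $\theta(x)=\E\Phi(o)$. The profile is \emph{$\eta$-stable} if no player $i$ can raise $\E U_i(o;\theta(x))$ by more than $\eta$ by changing the mixed actions of her nodes, with the argument $\theta(x)$ held fixed.

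\begin{lemma}\label{lem:node}
For all $n,d,\Lambda,\eta$ there is an $\eps>0$ such that every node game can be turned into an ordinary $n$-player game with the following properties.
\begin{enumerate}
\item Player $i$ has $O(2^{|V_{i+1}|})$ actions for each pair of a node in $V_i$ and an action of that node.
\item The payoffs at a pure profile have $O(1)$ bits, and they depend on $\Phi$ and the $U_i$ only through a single outcome.
\item From any $\eps$-ANE one can compute an $\eta$-stable profile without making queries.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda>0$ be small, and let $\Gamma\subset[0,1]^d$ be a grid of mesh $\lambda$. Player $i$ chooses a node $v_i$, an action $a_i$ of that node, a set $S_i\subseteq V_{i+1}$ and a guess $g_i\in\Gamma$. Player $1$ also chooses $y\in\Gamma$. Let $o=(v_i,a_i)_{i\in[n]}$. Put $\hat g_2=y$, and $\hat g_i=g_2$ for $i\ne2$. The payoff of player $i$ is
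\[
H_i-H_{i-1}-\lambda\|g_i-\hat g_i\|^2+\lambda^2U_i(o;g_i)-\mathbf 1[i=1]\,\lambda^3\|y-\Phi(o)\|^2,
\]
where $H_i=\mathbf 1[v_{i+1}\in S_i]-\mu_{i+1}(S_i)$ is a hide-and-seek term in the style of Alth\"ofer \cite{Alt94}.

Consider a $\lambda^4$-ANE. Let $x$ give each node the distribution of its action conditioned on the node being chosen, or an arbitrary action if it is never chosen. The constants below depend only on $n$, $d$ and $\Lambda$.

Let $D_i$ be the total variation distance between the law of $v_i$ and $\mu_i$. By changing only $S_{i-1}$, player $i-1$ can make $\E H_{i-1}=D_i$. So $\E H_{i-1}\ge D_i-\lambda^4$. By redrawing $v_i$ from $\mu_i$, player $i$ can make $\E H_{i-1}=0$ while keeping $\E H_i$ and losing $O(\lambda)$ on her other terms. Hence $D_i=O(\lambda)$.

Player $1$ can replace $y$ by the grid point nearest to $\E[\Phi(o)\mid v_1,a_1]$. This affects only her last term, so $\E\|y-\E[\Phi(o)\mid v_1,a_1]\|^2=O(\lambda)$. It follows that $\|\E y-\theta(x)\|=O(\sqrt\lambda)$. Player $i$ can replace $g_i$ by the grid point nearest to $\E\hat g_i$, losing at most $\lambda^2$ on the term with $U_i$. As $\hat g_i$ is chosen by another player, this gives $\E\|g_i-\E\hat g_i\|^2=O(\lambda)$. Applying this first to $i=2$ and then to the other players, we get $\E\|g_i-\theta(x)\|=O(\sqrt\lambda)$ for every $i$.

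Finally, player $i$ can redraw $a_i$ from any distribution that depends on $v_i$. This costs at most $O(\lambda^3)$ on her last term, so it raises $\E U_i(o;g_i)$ by at most $O(\lambda)$. Replacing $g_i$ by $\theta(x)$ and the laws of the nodes by the $\mu_j$ changes these expectations by $O(\sqrt\lambda)$. Thus $x$ is $O(\sqrt\lambda)$-stable.

Choose $\lambda$ small enough, rescale the payoffs to $[0,1]$, and round them to a sufficiently large constant number of bits.
\end{proof}

\subsection{The game}

The node game has three \emph{banks}, one for each color $\sigma\in\Z_3$. A bank is meant to hold a planted key of its color. Each player owns seven families of nodes.
\begin{itemize}
\item For each $\sigma$, player $i$ owns the \emph{address nodes} $(\sigma,i,j,\omega_1)$, for $j\in[k]$ and $\omega_1\in[h]$. An action consists of an address $u\in[M]$ and a \emph{report} $R$. The report lists a symbol $R(\vj,\omega_2)\in\F_q$ for every $\omega_2\in[h]$ and every index $\vj$ with $j_i=j$.
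\item For each $\sigma$, player $i+1$ owns the \emph{decoders} $(\sigma,i,\omega_2)$, for $\omega_2\in[h]$. An action is a list of $h$ polynomials, one for each layer $(\omega_1,\omega_2)$ with $\omega_1\in[h]$.
\item Each player owns one \emph{control node} with action set $\{0,1\}^{\Z_3}$. Only that of player $1$ is used.
\end{itemize}
The distribution $\mu_i$ picks a family uniformly and then a node of that family uniformly. Every node has at most $M^{1+1/k}$ actions, because $q^{hk^n}=M^{1/k}$.

\paragraph{Statistics.}
Fix a profile. Draw a uniform layer $\omega$ and an action of the decoder $(\sigma,i,\omega_2)$, and let $g$ be its polynomial for $\omega$. The \emph{score} of an address $u$ is
\[
\score^{\sigma,\Delta}_{i,j}(u)=\Pr\big[g\langle\Delta,i,j\rangle=\Enc(u)_\omega\big].
\]
By the distance of the code, the scores of two distinct addresses sum to at most $1.1$.

The \emph{experiment} $(\sigma,i)$ goes as follows. For every player, independently draw a uniform address node of bank $\sigma$ and its action. This gives an index $\vj$ and addresses $\vu$. Let $\omega_1$ and $R$ be those of player $i$. Draw a uniform $\omega_2$ and an action of the decoder $(\sigma,i,\omega_2)$, and let $g$ be its polynomial for $\omega=(\omega_1,\omega_2)$. Define three errors:
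\[
e^1_{\sigma,i}=\Pr[R(\vj,\omega_2)\ne X(\sigma,\vj,\vu)_\omega],\quad
e^2_{\sigma,i}=\Pr[g(\vj)\ne R(\vj,\omega_2)],\quad
e^3_{\sigma,i}=1-\E\score^{\sigma,0}_{i,j_i}(u_i).
\]
We use ten statistics in all.
\begin{itemize}
\item $\Err_\sigma=\sum_i(e^1_{\sigma,i}+e^2_{\sigma,i}+e^3_{\sigma,i})$.
\item $\Link_\sigma=\E\score^{\sigma,+1}_{1,j}(u)$, where $(j,u)$ comes from a uniform address node of player $1$ in bank $\sigma+1$.
\item $\Start=\Pr[u=z^*_{1,j}]$, where $(j,u)$ comes from a uniform address node of player $1$ in bank $0$.
\item $w_\sigma$ is the probability that the control node of player $1$ sets bit $\sigma$ to one.
\end{itemize}

\paragraph{The controller.}
The following quantities are functions of the statistics. First let
\[
\nu_\sigma=\clip(2-2000\,\Err_\sigma),\qquad
\ell_\sigma=\clip\Big(\frac{\Link_\sigma-0.2}{0.7}\Big),\qquad
S=\clip\Big(\frac{\Start-0.2}{0.7}\Big).
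\]
They indicate whether bank $\sigma$ holds a key, whether bank $\sigma+1$ holds the successor of that key, and whether bank $0$ holds the start. Next let $r_\sigma=\min\{\clip(w_\sigma),\nu_\sigma\}$, and
\[
r_*=\max\Big\{\min_\sigma r_\sigma,\ \max_\sigma\min\{r_\sigma,r_{\sigma+1},1-\ell_\sigma\}\Big\},\qquad
\xi_\sigma=\max\{r_\sigma-r_*,0\}.
\]
At most two coordinates of $\xi$ are positive. So we can write $\xi=a\cdot\iota(\varphi)$, with an \emph{amplitude} $a\ge0$ and a \emph{phase} $\varphi\in\mathbb R/3\Z$. Here
\[
\iota(\sigma+s)=(1-s)\boldsymbol e_\sigma+s\boldsymbol e_{\sigma+1}\qquad(0\le s\le1),
\]
the $\boldsymbol e_\sigma$ are the unit vectors, and $\varphi=0$ if $a=0$. With $|\varphi|$ denoting the distance from $\varphi$ to $0$, set
\begin{gather*}
t=|\varphi|+1-S,\qquad A=\clip(4a-1),\qquad \kappa=\max\big\{-t,\ \tfrac12\clip(4a-2)-\tfrac14\big\},\\
b=(1-A)\big(1-\min\{4a,1\}\cdot\clip(8t-1)\big),\qquad
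W=A\cdot\iota(\varphi+\kappa)+b\cdot\boldsymbol e_0\in[0,1]^{\Z_3}.
\end{gather*}
The vector $W$ is the desired next value of $\xi$. It moves the phase forward when the amplitude is high, moves it backward when the amplitude is middling, and returns to the start when the amplitude is low.

The quantities $\xi$, $A$, $b$ and $W$ are $O(1)$-Lipschitz in the statistics. Indeed, $\varphi$ varies at rate $O(1/a)$, and it enters only through terms multiplied by $A$ or by $\min\{4a,1\}$, both of which are at most $4a$.

\paragraph{Payoffs.}
Let $\tau=1/2000$. We specify the expected payoff of each action of each node.
\begin{itemize}
\item The address node $(\sigma,i,j,\omega_1)$, playing $(u,R)$, receives
\begin{equation}\label{eq:pay}
\sum_{\Delta\in\{-1,0,+1\}}A\,\xi_{\sigma-\Delta}\cdot\score^{\sigma-\Delta,\Delta}_{i,j}(u)\;+\;b\cdot\mathbf 1[\sigma=0,\ u=z^*_{i,j}].
\end{equation}
In addition, it receives $\tau/24$ times the probability that $R(\vj,\omega_2)=X(\sigma,\vj,\vu)_\omega$ in experiment $(\sigma,i)$, given the node and its action.
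\item The decoder $(\sigma,i,\omega_2)$ receives the probability that $g(\vj)=R(\vj,\omega_2)$ in experiment $(\sigma,i)$, given the node and its action.
\item The control node of player $1$, playing $y\in\{0,1\}^{\Z_3}$, receives $\sum_\sigma y_\sigma(W_\sigma-\clip(w_\sigma))$. The other control nodes receive zero.
\end{itemize}
Every statistic and payoff is a sum of $O(1)$ terms. Each term is an average over prescribed families, at most one for each player, possibly multiplied by a bounded $O(1)$-Lipschitz function of the statistics. Each family is drawn with probability $1/7$. After rescaling, we therefore have a node game with $d=10$ and $\Lambda=O(1)$. Its data at an outcome depend only on $z^*$ and on at most one cell of $X$.

In an $\eta$-stable profile, the average regret of the nodes in each family is $O(\eta)$. Here the regret of a node is the payoff of its best action minus its expected payoff.

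\subsection{Analysis}

Assume that $X$ is sound, and fix an $\eta$-stable profile for a small enough constant $\eta>0$. For each bank, define a key $\hat z^\sigma$ by letting $\hat z^\sigma_{i,j}$ be an address that maximizes $\score^{\sigma,0}_{i,j}$. Computing these keys takes no queries. If $\nu_\sigma>0$, we say that bank $\sigma$ is \emph{certified} and \emph{holds} $\hat z^\sigma$.

\begin{lemma}\label{lem:cert}
A certified bank $\sigma$ holds a planted key $z$ of color $\sigma$, and for all $\Delta,i,j$,
\begin{equation}\label{eq:score}
\score^{\sigma,\Delta}_{i,j}(u)\ge0.97\ \text{ if }u=z^\Delta_{i,j},\qquad
\score^{\sigma,\Delta}_{i,j}(u)\le0.13\ \text{ otherwise.}
\end{equation}
If bank $\sigma+1$ is also certified, then $\ell_\sigma$ is $1$ if that bank holds $z^{+1}$, and $0$ otherwise. If bank $0$ is certified, then $S$ is $1$ if it holds $z^*$, and $0$ otherwise.
\end{lemma}

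\begin{proof}
Write $\hat z=\hat z^\sigma$. We have $\Err_\sigma<0.001$. An address other than $\hat z_{i,j}$ has $\score^{\sigma,0}_{i,j}$ at most $0.55$, so
\[
\Pr[\vu\ne\hat z(\vj)]\le\sum_ie^3_{\sigma,i}/0.45\le0.003.
\]
Adding $e^1_{\sigma,i}$ and $e^2_{\sigma,i}$, we see that in each experiment $(\sigma,i)$,
\[
\Pr\big[g(\vj)\ne X(\sigma,\vj,\hat z(\vj))_\omega\big]\le0.004.
\]
Here $\omega$ and $\vj$ are uniform, and $(\omega,g)$ is independent of $\vj$. By averaging, some choice of one polynomial for each layer matches $90\%$ of the block of $\hat z$. By soundness, this block shares more than $k^n/4$ cells with the block of a planted key $z$ of color $\sigma$.

By Markov's inequality, with probability at least $0.97$ the polynomial $g$ disagrees with layer $\omega$ of the block of $\hat z$ on at most $0.15k^n$ indices. It then agrees with $f_{z,\omega}$ on more than $k^n/10$ indices, so $g=f_{z,\omega}$. This proves (\ref{eq:score}), and it follows that $\hat z=z$.

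Suppose that bank $\sigma+1$ holds $z'$. A random address node of that bank plays its address in $z'$ with probability at least $0.997$. If $z'=z^{+1}$, then $\Link_\sigma>0.9$ by (\ref{eq:score}). Otherwise $z'$ and $z^{+1}$ agree in fewer than $n$ coordinates, and $\Link_\sigma\le0.13+0.003+n/k<0.2$. The same argument applies to $\Start$.
\end{proof}

The next lemma says that the banks follow the controller.

\begin{lemma}\label{lem:drive}
Suppose that no certified bank holds an endpoint.
\begin{enumerate}
\item If $t<1/4$, then bank $0$ holds $z^*$ and $\varphi=t$.
\item If $W_\sigma\ge\tau$, then $\nu_\sigma=1$. If also $A=0$, then $\sigma=0$ and this bank holds $z^*$.
\item At most two coordinates of $W$ are positive. If $W_\sigma\ge\tau$ and $W_{\sigma+1}\ge\tau$, then $\ell_\sigma=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Banks with $\xi_\sigma>0$ are certified. If $\xi_\sigma$ and $\xi_{\sigma+1}$ are both positive, then $\ell_\sigma>0$ by the definition of $r_*$. In that case bank $\sigma+1$ holds the successor of the key in bank $\sigma$.

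We use the first claim only when $a>0$, and we prove it under that assumption. If $t<1/4$, then $|\varphi|<1/4$, so $\xi_0>0$. Also $S>0$, so bank $0$ holds $z^*$ and $S=1$. The start has no predecessor, so $\xi_2=0$ and $\varphi=t$.

For the other claims, we assign a planted \emph{target} key to each bank $\sigma'$ with $W_{\sigma'}>0$. We show that in (\ref{eq:pay}) the address of the target beats every other address by at least $W_{\sigma'}/12$.

If $A=0$, then $W=b\,\boldsymbol e_0$. The target of bank $0$ is $z^*$, and its margin is $b$.

Now let $A>0$, so that $a>1/4$. Write $\varphi=\sigma+s$ with $0\le s<1$, and let $z$ be the key in bank $\sigma$. Since $z$ is not an endpoint, it has a successor, and bank $\sigma+1$ holds this successor if $s>0$. If $b>0$, then $t<1/4$. In that case $\sigma=0$, $z=z^*$ and $0\le s+\kappa<1/2$.

The targets of banks $\sigma$ and $\sigma+1$ are $z$ and $z^{+1}$. For each of these two banks $\sigma'$, all nonzero terms of (\ref{eq:pay}) favor the target. By (\ref{eq:score}), its margin is at least
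\[
0.84\,\big(Aa+b\cdot\mathbf 1[\sigma'=0]\big)\ge W_{\sigma'}/12.
\]

Since $|\kappa|\le1/4$, the third bank has $W_{\sigma+2}>0$ in only two cases.
\begin{itemize}
\item If $s+\kappa<0$, then $s<1/4$. Also $z\ne z^*$, since otherwise $\kappa\ge-t=-s$. The target is the predecessor of $z$.
\item If $s+\kappa>1$, then $s>3/4$. The target is the successor of $z^{+1}$.
\end{itemize}
In both cases the target exists, because no certified bank holds an endpoint. The term of (\ref{eq:pay}) that favors the target has weight at least $3Aa/4$, and the only other term has weight at most $Aa/4$. The margin is thus at least $(0.84\cdot\frac34-\frac14)Aa\ge A/12\ge W_{\sigma+2}/12$.

In all cases $W$ has at most two positive coordinates, and if there are two, their targets are consecutive on a line. It remains to show that a bank $\sigma'$ with $W_{\sigma'}\ge\tau$ has $\nu_{\sigma'}=1$ and holds its target $z'$.

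The margin is at least $\tau/12$ and the report is worth at most $\tau/24$. So an action with a wrong address has regret at least $\tau/24$, and hence $\vu=z'(\vj)$ with probability $1-O(\eta)$. An address node could play its address in $z'$ and report the true block of $z'$. This maximizes (\ref{eq:pay}) and makes the report correct with probability $1-O(\eta)$. Therefore $e^1_{\sigma',i}=O(\eta)$.

The reports thus equal $f_{z',\omega}(\vj)$ with probability $1-O(\eta)$. The decoders could play the polynomials $f_{z',\omega}$, so $e^2_{\sigma',i}=O(\eta)$. Distinct polynomials disagree on $90\%$ of the indices, so $g=f_{z',\omega}$ with probability $1-O(\eta)$. This gives $e^3_{\sigma',i}=O(\eta)$ and $\hat z^{\sigma'}=z'$. For small $\eta$ we get $\Err_{\sigma'}\le1/2000$, that is, $\nu_{\sigma'}=1$.
\end{proof}

\begin{lemma}\label{lem:end}
One of the three keys $\hat z^\sigma$ is an endpoint.
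\end{lemma}

\begin{proof}
Suppose not, so that Lemma~\ref{lem:drive} applies. The regret of the control node of player $1$ is at least $(W_\sigma-w_\sigma)^2$ for each $\sigma$. So $|w_\sigma-W_\sigma|\le\tau$ when $\eta$ is small. If $W_\sigma\ge\tau$, then $r_\sigma=w_\sigma$, and otherwise $r_\sigma\le2\tau$. Part 3 of Lemma~\ref{lem:drive} now gives $r_*\le2\tau$. Hence
\begin{equation}\label{eq:fix}
\|\xi-W\|_1\le9\tau<0.005.
\end{equation}
Write $W=a'\iota(\varphi')$, where $a'=A+b$. By (\ref{eq:fix}), $|a-a'|<0.005$.

If $a\le1/8$, then $a'=b\ge1/2$, which is impossible. So $a>1/8$. The distance between $\varphi$ and $\varphi'$ is then at most
\[
\|\iota(\varphi)-\iota(\varphi')\|_1\le2\|\xi-W\|_1/a<1/8.
\]
We reach a contradiction in each of the remaining cases.
\begin{itemize}
\item If $a\ge1/2$, then $A=1$, $b=0$ and $a'=1$. So $a>3/4$, $\kappa=1/4$ and $\varphi'=\varphi+1/4$.
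\item If $a<1/2$ and $t\le1/8$, then $b=1-A$ and $a'=1$, which is too far from $a$.
\item If $a\le1/4$ and $t>1/8$, then $A=0$, $\varphi'=0$ and $W_0=a'>\tau$. By part 2 of Lemma~\ref{lem:drive}, bank $0$ holds $z^*$. So $S=1$ and $|\varphi|=t>1/8$.
\item If $1/4<a<1/2$ and $1/8<t<1/4$, then $\varphi=t$ by part 1 of Lemma~\ref{lem:drive}, and $\kappa=-t$. So $\varphi'=0$, while $\varphi>1/8$.
\item If $1/4<a<1/2$ and $t\ge1/4$, then $b=0$ and $\kappa=-1/4$. So $\varphi'=\varphi-1/4$.\qedhere
\end{itemize}
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:large}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The upper bound $m^n$ is trivial. Let $\eta$ be the constant of Section~\ref{sec:reduc}, and let $\eps$ be given by Lemma~\ref{lem:node}. Both depend only on $n$.

Fix $\delta\in(0,1)$ and $C>0$. Take $k\ge4n/\delta$ so large that $k^n-nk\ge2C+2$ and Lemma~\ref{lem:hard} holds with parameters $\delta/2$ and $2C+2$. The number of nodes does not depend on $q$. So the game of Lemma~\ref{lem:node} has at most $cM^{1+1/k}$ actions per player, for some $c=c(n,k)$.

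Given a large $m$, let $q$ be the largest prime with $cM^{1+1/k}\le m$. Duplicate actions until every player has exactly $m$. By Bertrand's postulate, $m=O_{n,k}(M^{1+1/k})$. Hence $m\le M^2$ and $2m^{n-\delta}\le M^{n-\delta/2}$.

Suppose that an algorithm finds an $\eps$-ANE with probability $p$ using $m^{n-\delta}$ queries. A payoff entry depends on $z^*$ and on at most one cell of $X$. So each query to the game can be simulated with two queries to $X$, one to read the cell and one to erase it.

From the output, compute a profile of the node game, and return one of the three keys $\hat z^\sigma$ at random. By Lemmas \ref{lem:sound}, \ref{lem:node} and \ref{lem:end}, this key is an endpoint with probability at least $(p-3M^{-2C-2})/3$. Lemma~\ref{lem:hard} gives $p\le6M^{-2C-2}<m^{-C}$. As $\delta$ was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
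Assume $\eps<1$, and write the two actions as $0$ and $1$. Put $K=\lceil8n/\eps\rceil$ and $D=\sqrt n\,(\log_2K)^2=o(n)$. A \emph{grid profile} is a vector $\vx\in\{0,1/K,\dots,1\}^n$, where $x_i$ is the probability of action $1$. Rounding an exact equilibrium to the grid does not enlarge any support, and it changes each payoff by at most $n/K$. So some grid profile $\vx^*$ is an $(\eps/4)$-WSNE.

Write $\vx(\va)$ for the probability of $\va$ under $\vx$. The \emph{level} of $\vx$ is $\ell=\lfloor\sum_iH(x_i)\rfloor$, where $H$ is the binary entropy. Call $\va$ \emph{typical} for $\vx$ if $\vx(\va)\le2^{D-\ell}$. Call $\vc\in\{0,1\}^n$ a \emph{center} of $\vx$ if it is typical and $\sum_i|x_i-c_i|\le\ell/2+D$. Let $B_\ell(\vc)$ be the Hamming ball of radius $\ell/2+2D$ around $\vc$.

By Hoeffding's inequality, $\va\sim\vx$ is typical with probability at least $1-\eps/32$. For a center $\vc$, it also lies in $B_\ell(\vc)$ with probability at least $1-\eps/32$. Since $H(x)\ge4x(1-x)$, for $\vc\sim\vx$ we have
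\[
\E\sum_i|x_i-c_i|=\sum_i2x_i(1-x_i)\le(\ell+1)/2.
\]
So, by Hoeffding's inequality again, $\vc\sim\vx$ is a center with probability at least $1/2$. Centers are typical, so every grid profile of level $\ell$ has at least $2^{\ell-D-1}$ centers.

For each $\ell\in\{0,\dots,n\}$, the algorithm draws a set $R_\ell\subseteq\{0,1\}^n$ without making queries. It includes each point independently with probability $p_\ell=\min\{1,Z\,2^{D-\ell}\}$, where $Z$ is a large constant times $n\log K/\eps^2$. For a grid profile $\vx$ of level $\ell$ and a center $\vc$, it estimates $u_i(a',\vx_{-i})$ by
\[
\frac1{p_\ell}\sum_{\substack{\va\in R_\ell\cap B_\ell(\vc)\\ \va\text{ typical for }\vx}}\vx(\va)\,u_i(a',\va_{-i}).
\]
The mean of this estimate is within $\eps/16$ of the true value. If $p_\ell<1$, it is a sum of independent terms in $[0,1/Z]$. We apply Chernoff bounds and a union bound over the $2^{O(n\log K)}$ choices of $\vx$, $\vc$, $i$ and $a'$. With probability $0.99$, all estimates are accurate to within $\eps/8$, and
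\[
|R_\ell\cap B_\ell(\vc)|\le6\big(p_\ell|B_\ell(\vc)|+n\big)\quad\text{for all $\ell$ and $\vc$.}
\]
The algorithm aborts if this last bound fails.

Say that $\vc$ is \emph{marked} at level $\ell$ if it is a center of some grid profile of level $\ell$ whose estimated payoffs satisfy the $(\eps/2)$-WSNE condition. When the estimates are accurate, any such profile is an $\eps$-WSNE, and every center of $\vx^*$ is marked at the level of $\vx^*$.

Whether $\vc$ is marked is decided by querying the points of $R_\ell\cap B_\ell(\vc)$ and their neighbors. A ball of radius $r$ has at most $8^r\sum_{\va}8^{-|\va|}=8^r(9/8)^n$ points. So this test takes at most $2^{\ell/2+O(D)}(9/8)^n$ queries.

For every $\ell$, the algorithm searches for a marked point with $2^{(n-\ell)/2+O(D)}$ quantum evaluations of the test. It checks each result, and outputs a profile that witnesses a marked point. At the level of $\vx^*$ the search succeeds with probability $0.99$. The total number of queries is
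\[
\sum_{\ell=0}^n2^{(n-\ell)/2}\cdot2^{\ell/2}(9/8)^n\cdot2^{O(D)}=\big(9\sqrt2/8\big)^{n+o(n)}.\qedhere
\]
\end{proof}

\section{Conclusion}\label{sec:conclude}

With a fixed number of players, quantum queries give no polynomial advantage in finding an approximate Nash equilibrium, already for a fixed constant $\eps$. With many players and two actions, they save an exponential factor over reading the game.

Several questions remain open. We have not found the right exponent for binary-action games: can the bound of Theorem~\ref{thm:large} be lowered to $2^{n/2+o(n)}$? That theorem counts only queries, and we make no claim about running time. Our lower bound also applies only to queries, whereas that of \cite{GR18} applies to communication. Do two players who each know their own payoffs need to exchange $m^{2-o(1)}$ qubits? The proof of Lemma~\ref{lem:hard} follows the state of the algorithm query by query, and we do not know how to adapt it to protocols.

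\end{document}
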